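# Layered Charges and Embedded Minimal Surfaces of Prescribed Topology

Claude

*Autonomous unpublished manuscript*

**Abstract**

We solve a polylinear differential equation for charges arranged in layers, for generic values of the charges, when the first layer has one point and some inner layer has two. Its solutions are the balanced configurations of catenoidal necks in Traizet's construction of minimal surfaces. It follows that for every $r\ge3$ and every $g>(r-1)(r-2)/2$ there is a complete embedded minimal surface in $\mathbb R^3$ of finite total curvature with genus $g$ and $r$ ends. Thus, for each number of ends, the existence part of the Hoffman–Meeks conjecture holds with at most finitely many exceptions. The range is the largest that balanced configurations with strictly ordered ends can give. For $r\ge6$ and $g\ge(r-1)(r-2)/2+3$ the surface can be chosen without symmetries.

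## I. Introduction

The subject of this paper is the equation

$$
H[y_1,\dots,y_N]:=\sum_{k=1}^{N}c_k^2\,\frac{y_k''}{y_k}-\sum_{k=1}^{N-1}c_kc_{k+1}\,\frac{y_k'\,y_{k+1}'}{y_k\,y_{k+1}}=0,\qquad y_k(z)=\prod_{i=1}^{n_k}(z-p_{k,i}),\tag{1}
$$

which becomes polylinear on multiplication by $y_1\cdots y_N$. It expresses the vanishing of the forces

$$
F_{k,i}=\sum_{j\ne i}\frac{2c_k^2}{p_{k,i}-p_{k,j}}-\sum_{j}\frac{c_kc_{k-1}}{p_{k,i}-p_{k-1,j}}-\sum_{j}\frac{c_kc_{k+1}}{p_{k,i}-p_{k+1,j}},\tag{2}
$$

where sums over the absent layers $0$ and $N+1$ are omitted.

Loutsenko [1] described equilibria of several species of charges, of arbitrary values and signs, by one polylinear equation of this kind. The electrostatics of Stieltjes is a special case of his construction. In (1) the species form layers, and each layer interacts only with itself and its neighbours.

For positive $c_k$ the forces (2) have a geometric meaning, found by Traizet [2], who also studied them by means of polynomials [2, 3]. Take $r=N+1$ horizontal planes, and join the $k$th to the next by small catenoidal necks of size $c_k$ at the points $p_{k,i}$. If the forces vanish and the equilibrium is non-degenerate, this model can be perturbed to a minimal surface. The difficulty is to find such equilibria.

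We apply (1) to the question of which topologies occur. According to the Hoffman–Meeks conjecture (see [4]), a complete embedded minimal surface of finite total curvature with genus $g$ and $r\ge3$ ends exists if and only if $g\ge r-2$.

For $r=3$ existence is due to Costa, Hoffman and Meeks [5, 6]. Weber and Wolf [7] constructed surfaces with $g=r-2$, without proving that they are embedded. Embedded examples with any number of ends were found by Kapouleas [8] and Traizet [2]. These families rest on a rotational symmetry of high order, which restricts the genus by congruences. Particular configurations with less symmetry are treated in [2, 3]. To our knowledge, there was no $r\ge5$ for which all sufficiently large genera were known to occur.

We prove that every genus $g>(r-1)(r-2)/2$ occurs, for every $r$. This does not prove the whole conjecture: the smaller genera and the non-existence statement remain open.

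The method is to treat the neck sizes as charges, free to take either sign. When the signs alternate, every interaction is repulsive. If two points are then held fixed, the problem is of Stieltjes type and can be solved completely. Such charges describe no surface. However, the equations are algebraic in the charges, so the number of equilibria and their non-degeneracy carry over to generic positive values.

Section II recalls Traizet's theorem and the constraint it puts on the genus. Section III treats alternating charges, and section IV passes to neck sizes. The existence theorem is proved in section V, and surfaces without symmetries are constructed in section VI. Open questions are collected in the last section.

## II. Polylinear Equation and Minimal Surfaces

A *configuration of type* $(n_1,\dots,n_N)$ is a collection of points $p_{k,i}\in\mathbb C$, $1\le i\le n_k$, in which points of the same layer or of adjacent layers are distinct. It is *balanced* if all the forces (2) vanish. We do not distinguish configurations that differ by a renumbering within layers. Put $n=\sum n_k$ and

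$$
W(c)=\sum_{k=1}^Nn_k(n_k-1)c_k^2-\sum_{k=1}^{N-1}n_kn_{k+1}c_kc_{k+1}.
$$

**Lemma 1.** *For every configuration,*

$$
H[y_1,\dots,y_N]=\sum_{k,i}\frac{F_{k,i}}{z-p_{k,i}},\qquad \sum_{k,i}F_{k,i}=0,\qquad \sum_{k,i}p_{k,i}F_{k,i}=W(c).\tag{3}
$$

Proof: Each term of $H$ has only simple poles and v. Adding their partial fraction expansions gives the first identity. The other two follow from $H=Wz^{-2}+O(z^{-3})$ at infinity. ∎

So a balanced configuration solves (1) and has $W(c)=0$. Translations and complex dilations preserve balance, and therefore the matrix $\partial F/\partial p$ of a balanced configuration has rank at most $n-2$. The configuration is *non-degenerate* if the rank equals $n-2$.

Set $r=N+1$ and

$$
C_k=n_kc_k,\qquad C_0=C_r=0,\qquad Q_k=C_{k-1}-C_k\quad(1\le k\le r).
$$

We use the following result.

**Theorem 1** (Traizet [2]). *Let all $c_k>0$, let $p$ be a non-degenerate balanced configuration, and suppose that $dW(c)\ne0$. Then there is a family $M_t$, $0<t<\varepsilon$, of complete minimal surfaces in $\mathbb R^3$ of finite total curvature, with genus $\sum(n_k-1)$ and $r$ embedded horizontal ends. After scaling, the logarithmic growths of the ends tend to $Q_1,\dots,Q_r$ as $t\to0$. If*

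$$
Q_1<Q_2<\dots<Q_r,\tag{4}
$$

*then $M_t$ is embedded for small $t$.*

*Suitably scaled, $M_t$ consists of $r$ nearly horizontal sheets, the $k$th being joined to the next by $n_k$ necks. These necks shrink to the points $p_{k,i}$ and converge to catenoids after magnification.*

Condition (4) says that the sequence $C_0,\dots,C_r$ is strictly concave. It defines an open convex cone $\mathcal K$ of positive vectors $c$. The cone consists of the combinations, with positive coefficients, of the vectors

$$
T^{(j)}:\qquad C_k=\min\{k(r-j),\ j(r-k)\},\qquad j=1,\dots,N.
$$

For $T^{(j)}$ one has

$$
\sum_kQ_k^2=rj(r-j),\qquad \sum_kC_k=\tfrac12\,rj(r-j).\tag{5}
$$

In the variables $C_k$,

$$
W=\frac12\sum_{k=1}^rQ_k^2-\sum_{k=1}^N\frac{C_k^2}{n_k}.\tag{6}
$$

A quadratic lower bound for the genus of these surfaces goes back to Traizet. We include a proof of the form that we need.

**Proposition 1.** *If $r\ge3$ and $W$ has a zero in $\mathcal K$, then $\sum(n_k-1)>(r-1)(r-2)/2$.*

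Proof: By (5), the inequality $\sum C_k\ge\frac12\sqrt{r(r-1)}\,\|Q\|$ holds for each $T^{(j)}$. Its left side is linear, so the triangle inequality makes it strict in $\mathcal K$. At a zero of $W$, the Cauchy–Schwarz inequality and (6) give

$$
n\ \ge\ \frac{(\sum C_k)^2}{\sum C_k^2/n_k}=\frac{2(\sum C_k)^2}{\|Q\|^2}>\frac{r(r-1)}2 .
$$

Subtract $N=r-1$ from both sides. ∎

## III. Chains of Alternating Charges

Consider layers $0,1,\dots,L$ with $m_0=2,m_1,\dots,m_L$ points and non-zero complex charges $e_0,\dots,e_L$. Assume that $m_k\ge2$ for $k<L$.

Layer $0$ is pinned at $\{-1,1\}$, and the other points are called *free*. We call this system a *chain*. An *equilibrium* of the chain is a configuration in which the forces (2) vanish at all free points. It is *non-degenerate* if the Jacobian of these forces with respect to the free points is invertible. Put

$$
\nu=\prod_{k=1}^{L}\binom{m_{k-1}+m_k-2}{m_k}.\tag{7}
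$$

The next proposition follows the convexity argument of Stieltjes [9, §§6.7–6.8]. It is also an instance of Varchenko's theorem on the bounded regions of a real hyperplane arrangement [10].

**Proposition 2.** *Let the charges be real, with $e_ke_{k+1}<0$ for all $k$. Then every equilibrium is real and non-degenerate, and layer $k$ lies strictly between the extreme points of layer $k-1$.*

*Prescribe, for each $k$, how many points of layer $k$ lie in each of the $m_{k-1}-1$ gaps of layer $k-1$. Each such pattern is realized by exactly one equilibrium. In particular, there are exactly $\nu$ equilibria.*

Proof: Denote the points by $x_u$, and call two points neighbours if they lie in the same layer or in adjacent layers. The equations are

$$
\sum_{v}\frac{w_{uv}}{x_u-x_v}=0\qquad(u\text{ free}),
$$

where $v$ runs over the neighbours of $u$. The weights $w_{uv}$ are of the form $2e_k^2$ or $-e_ke_{k+1}$, so they are positive. Complex conjugation gives

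$$
\sum_v\frac{w_{uv}}{|x_u-x_v|^2}\,(x_u-x_v)=0 .
$$

Hence each free point is a convex combination of its neighbours, with positive coefficients.

If the largest imaginary part is attained at a free point, it is attained at all its neighbours. The graph of neighbours is connected, so it is then attained at a pinned point. The same holds for the smallest imaginary part. Thus all the points are real.

For $k\ge1$, take a rightmost point of the union of the layers $k,\dots,L$. It has a neighbour on its right, which can only belong to layer $k-1$. The same argument applies on the left. This proves the nesting of the layers.

Now fix a pattern, and number each layer from left to right. The real configurations with this pattern form a bounded open convex polytope. It is non-empty, since the layers can be placed one after another.

The forces are the partial derivatives of

$$
\Phi=\sum_{\{u,v\}}w_{uv}\log|x_u-x_v|,
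$$

summed over pairs of neighbours. This function tends to $-\infty$ at the boundary of the polytope. Its second differential is

$$
-\sum_{\{u,v\}}w_{uv}\frac{(\xi_u-\xi_v)^2}{(x_u-x_v)^2},
$$

with $\xi=0$ at the pinned points. By connectedness it is negative definite. So $\Phi$ has exactly one critical point in the polytope, and that point is non-degenerate.

Finally, the $k$th factor of (7) is the number of ways to distribute $m_k$ points among $m_{k-1}-1$ gaps. ∎

**Proposition 3.** *There is a non-zero polynomial $D(e_0,\dots,e_L)$ such that, for all complex charges with $D\ne0$, the following hold.*

*(i) The chain has exactly $\nu$ equilibria, and all are non-degenerate.*

*(ii) If $L\ge2$ and $m_1\ge3$, some equilibrium is not invariant under $z\mapsto-z$.*

Proof: Let $S\subset(\mathbb C^*)^{L+1}$ be the set of charges for which (i) and (ii) hold. Both statements are built from polynomial equations and inequations by logical operations and quantifiers over $\mathbb C$. By Chevalley's theorem (elimination of quantifiers), $S$ is constructible.

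By Proposition 2, $S$ contains all real charges with alternating signs. For (ii), choose a pattern in which all of layer $2$ lies in the leftmost gap of layer $1$. Layer $1$ has at least two gaps, so this pattern is not symmetric.

The alternating charges form a non-empty open subset of $\mathbb R^{L+1}$, which is Zariski dense in $\mathbb C^{L+1}$. A Zariski dense constructible set contains the complement of a hypersurface. ∎

## IV. Balanced Configurations for Generic Neck Sizes

Proposition 3 cannot be applied directly to a balanced configuration, because the neck sizes are confined to the quadric $W=0$. This quadric contains no alternating real charges, and might lie inside the exceptional hypersurface. We avoid the difficulty by pinning an inner layer. The system then splits into two chains, neither of which involves all the charges.

Suppose that

$$
N\ge3,\qquad n_1=1,\qquad n_k\ge2\ \ (1<k<N),\qquad n_s=2\ \text{ for some }1<s<N.\tag{8}
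$$

A configuration is *normalized* if layer $s$ is $\{-1,1\}$. The layers $s,s-1,\dots,1$ then form the *lower chain*, and the layers $s,s+1,\dots,N$ form the *upper chain*. Let $D_-(c_1,\dots,c_s)$ and $D_+(c_s,\dots,c_N)$ be the polynomials that Proposition 3 gives for these chains.

**Theorem 2.** *Assume (8). Let $\mathcal O$ be an open set of positive vectors $c$ in which $W$ has a zero. Then $\mathcal O$ contains a vector $c$ with*

$$
W(c)=0,\qquad dW(c)\ne0,\qquad D_-D_+\ne0 .
$$

*For such $c$, the normalized balanced configurations are precisely the pairs formed by an equilibrium of the lower chain and an equilibrium of the upper chain. All are non-degenerate, and their number is*

$$
\prod_{k=1}^{s-1}\binom{n_k+n_{k+1}-2}{n_k}\ \prod_{k=s+1}^{N}\binom{n_{k-1}+n_k-2}{n_k}.\tag{9}
$$

Proof: Since $n_1=1$, we can write

$$
W=n_2c_2\,\bigl(h(c')-c_1\bigr),\qquad c'=(c_2,\dots,c_N),
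$$

where $h$ is a polynomial divided by $c_2$. In particular $\partial W/\partial c_1\ne0$. The set of $c'$ with $(h(c'),c')\in\mathcal O$ is open and non-empty.

The function $D_+$ is a non-zero polynomial in $c'$. The rational function $D_-(h(c'),c_2,\dots,c_s)$ is also not identically zero. Indeed, fix positive $c_2,\dots,c_{N-1}$ such that $D_-$ is a non-zero polynomial in its first argument. Since $s<N$, the variable $c_N$ enters only through $h$, and $h$ is a non-constant polynomial in $c_N$. So the required $c$ exists.

A normalized balanced configuration restricts to an equilibrium of each chain. Conversely, take an equilibrium of each chain. Their free points do not interact, so the union is a configuration in which all forces vanish outside layer $s$. For the two remaining forces, at $-1$ and $1$, Lemma 1 gives

$$
F_{s,1}+F_{s,2}=0,\qquad F_{s,2}-F_{s,1}=W(c)=0 .
$$

Hence the union is balanced.

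Delete from $\partial F/\partial p$ the two rows and the two columns belonging to layer $s$. What remains is block diagonal, and the blocks are the Jacobians of the two chains. Both are invertible, so the rank is $n-2$. The count (9) follows from (7). ∎

## V. Embedded Surfaces of Prescribed Topology

**Theorem 3.** *For all integers $r\ge3$ and $g>(r-1)(r-2)/2$ there is a complete embedded minimal surface in $\mathbb R^3$ of finite total curvature with genus $g$ and $r$ ends.*

Proof: For $r=3$ this is the result of [6]. Let $r\ge4$, so that $N\ge3$, and take the type

$$
(1,2,\dots,N-1,m),\qquad m=N+g-\frac{N(N-1)}2>N .
$$

It satisfies (8) with $s=2$, and $\sum(n_k-1)=g$.

We evaluate (6) at two points of the closure of $\mathcal K$. At $T^{(N)}$ we have $C_k=k$ for $1\le k\le N$. So by (5),

$$
W(T^{(N)})=\sum_{k=1}^N\Bigl(k-\frac{k^2}{n_k}\Bigr)=N-\frac{N^2}{m}>0 .\tag{10}
$$

At $T^{(1)}$ we have $C_1=N$ and $n_1=1$. Therefore

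$$
W(T^{(1)})\le\frac{N(N+1)}2-N^2<0 .\tag{11}
$$

Thus $W$ takes both signs in the convex set $\mathcal K$, and has a zero there.

Theorem 2, with $\mathcal O=\mathcal K$, gives neck sizes that satisfy (4) and $dW\ne0$. For these sizes there is a non-degenerate balanced configuration, since (9) is positive. Theorem 1 completes the proof. ∎

Together with Proposition 1, the proof determines exactly which topologies these configurations produce.

**Corollary 1.** *Let $r\ge4$. A non-degenerate balanced configuration with $r-1$ layers, genus $g$ and property (4) exists if and only if $g>(r-1)(r-2)/2$.*

The count (9) also shows that the genus and the limiting growths are far from determining the configuration.

**Corollary 2.** *For each $r\ge5$ there is $\kappa_r>0$ with the following property. For all large $g$ there are at least $\kappa_r2^g/\sqrt g$ pairwise non-similar configurations, with the same type and the same neck sizes, each of which is the limit of a family of embedded minimal surfaces with genus $g$ and $r$ ends.*

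Proof: Take the type $(1,2,\dots,N-2,a,b)$, with $|a-b|\le1$ and

$$
a+b-2=g-\frac{(N-2)(N-3)}2 .
$$

For large $g$ we have $a,b>N$. Then the sum in (10) is positive, and (11) still holds. So Theorems 2 and 1 apply.

The number (9) is at least $\binom{a+b-2}{b}$, which has the stated order of growth. A similarity between normalized configurations is one of the four maps $z\mapsto\pm z,\pm\bar z$, so each similarity class is counted at most four times. ∎

**Example:** For four ends the solution is hypergeometric, as in the examples of [2, 3], and the exceptional neck sizes can be avoided explicitly.

Take the type $(1,2,m)$, of genus $m$, with $c_3=1$ and $c_2=\gamma$. The equation $W=0$ gives $c_1=\gamma-m+m(m-1)/(2\gamma)$. Condition (4) becomes

$$
\sqrt{m(m-1)/6}<\gamma<(m-1)/2 ,
$$

and this interval is non-empty exactly when $m\ge4$.

Let $2\gamma\notin\mathbb Z$. We have $y_1=z$ and $y_2=z^2-1$, while $y_3$ is the monic eigenpolynomial of degree $m$ of

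$$
\mathcal L=(z^2-1)\partial_z^2-2\gamma z\,\partial_z .
$$

The eigenvalue in degree $j$ is $\mu_j=j(j-1-2\gamma)$. The exponents at $\pm1$ are $0$ and $1+\gamma$, so the roots of $y_3$ are simple and differ from $\pm1$.

As in [1, section II], the linear evolution $\dot y=(\mathcal L-\mu_m)y$ of monic polynomials moves the roots by

$$
\dot p_{3,i}=-(p_{3,i}^2-1)F_{3,i}.
$$

At the equilibrium its linearization has the eigenvalues $\mu_j-\mu_m=(j-m)(j+m-1-2\gamma)$, $0\le j<m$. None of them vanishes, so the configuration is non-degenerate.

## VI. Surfaces without Symmetries

The first embedded example with no symmetries, of genus 45 with five ends, was found in [2]. Further examples are reported in [3]. The independence of the two chains allows us to obtain such surfaces in nearly the whole range of Theorem 3.

We first solve one chain by means of (1). It consists of the pinned layer with charge $c_3$, five points with charge $c_2$, and one point $a$ with charge $c_1$. Put $\gamma=c_3/c_2$ and $\delta=c_1/c_2$.

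**Lemma 2.** *There is an open disc $U\subset\mathbb R^2$, centred at $(\gamma,\delta)=(15/4,\,5/2)$, with the following property. If $(\gamma,\delta)\in U$ and Proposition 3(i) holds for this chain, then $a$ is real and non-zero in one equilibrium, and purely imaginary and non-zero in another.*

Proof: Let $y$ be the polynomial of the five points, and let $q=z^2-1$. Apply Lemma 1 to these three layers alone. Only the forces at $\pm1$ can be non-zero, and their sum vanishes. Hence $H$ is a constant multiple of $1/q$, that is,

$$
y''-\Bigl(\frac{\delta}{z-a}+\gamma\frac{q'}q\Bigr)y'+\frac{\lambda}{q}\,y=0,\qquad \lambda=-5(4-2\gamma-\delta).\tag{12}
$$

The value of $\lambda$ is read off at infinity.

Put $x=z-a$, and write $q=x^2+ux+v$, where $u=2a$ and $v=a^2-1$. Let $y=\sum\eta_jx^j$, so that $\eta_5=1$ and $\eta_6=0$. The vanishing of the force at $a$ means that $\eta_1=0$. Multiplying (12) by $xq$ and comparing coefficients gives

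$$
v(j+1)(j-\delta)\,\eta_{j+1}+uj(j-1-\gamma-\delta)\,\eta_j+(j-6)(j+3-2\gamma-\delta)\,\eta_{j-1}=0 .\tag{13}
$$

Near the given point we have $2\gamma+\delta\approx10$, so the last coefficient is non-zero for $1\le j\le5$. Therefore $a$ determines $y$.

The equations with $j=2,\dots,5$ form a homogeneous tridiagonal system for $\eta_2,\dots,\eta_5$. Its determinant must vanish, which gives

$$
u^4-(f_2+f_3+f_4)\,u^2v+f_2f_4\,v^2=0,\qquad
f_j=\frac{(j-\delta)(j-5)(j+4-2\gamma-\delta)}{j\,(j-1-\gamma-\delta)(j-\gamma-\delta)}.
$$

Since $u$ and $v$ cannot both vanish, $v\ne0$. So $\sigma=u^2/v=4a^2/(a^2-1)$ is a root of

$$
R(\sigma)=\sigma^2-(f_2+f_3+f_4)\sigma+f_2f_4 .
$$

At $(\gamma,\delta)=(15/4,5/2)$ we find

$$
f_2=-\tfrac{16}{119},\qquad f_3=\tfrac{16}{221},\qquad f_4=\tfrac4{39}.
$$

Thus $R(0)<0<R(4)$ at this point, and hence throughout a small disc $U$. The roots of $R$ satisfy $\sigma_-<0<\sigma_+<4$.

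Now $a^2=\sigma/(\sigma-4)$ is positive for $\sigma_-$ and negative for $\sigma_+$. This leaves four possible values of $a$, all non-zero: two real and two purely imaginary. By (7) the chain has exactly four equilibria. Since $a$ determines the equilibrium, all four values occur. ∎

**Theorem 4.** *For all $r\ge6$ and $g\ge(r-1)(r-2)/2+3$ there is a complete embedded minimal surface of finite total curvature, with genus $g$ and $r$ ends, which is preserved by no isometry of $\mathbb R^3$ other than the identity.*

Proof: Here $N\ge5$. Take

$$
(n_1,n_2,n_3)=(1,5,2),\qquad n_k=k\ \ (4\le k<N),\qquad n_N=m,
$$

with $m=N+g-N(N-1)/2-2\ge N+1$. This type has genus $g$ and satisfies (8) with $s=3$.

Let $\mathcal O$ be the set of $c\in\mathcal K$ with $(\gamma,\delta)\in U$. It is open and convex. Both $T^{(N)}$ and $T^{(3)}$ have $C_1:C_2:C_3=1:2:3$, which corresponds to the centre of $U$. So both lie in the closure of $\mathcal O$. By (5) and (6),

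$$
W(T^{(N)})=-\frac3{10}+N-\frac{N^2}m\ \ge\ -\frac3{10}+\frac N{N+1}>0,
$$

$$
\frac{W(T^{(3)})}{(r-3)^2}\le\frac{3r}{2(r-3)}-\Bigl(1+\frac45+\frac92\Bigr)<0 .
$$

Hence $W$ has a zero in $\mathcal O$. Choose $c$ by Theorem 2.

The upper chain has at least two free layers, the first with four points. By Proposition 3(ii), it has an equilibrium that is not invariant under $z\mapsto-z$. This equilibrium cannot be invariant under both $z\mapsto\bar z$ and $z\mapsto-\bar z$.

If it is not invariant under $z\mapsto\bar z$, use Lemma 2 to choose an equilibrium of the lower chain with $a$ real and non-zero. Otherwise choose one with $a$ purely imaginary and non-zero.

An isometry of the plane that preserves every layer preserves $\{-1,1\}$, so it is one of $z\mapsto\pm z,\pm\bar z$. Of the three non-trivial maps, two move $a$, and the third does not preserve the upper chain. So the resulting non-degenerate balanced configuration has no symmetry.

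Let $M_t$ be the embedded surfaces given by Theorem 1. As in [2], it remains to pass symmetries to the limit. Suppose that $M_t$ has a non-trivial symmetry for a sequence $t\to0$.

Such a symmetry preserves the vertical axis direction up to sign, because the ends are horizontal. It therefore preserves the set where the normal is horizontal. For small $t$ this set consists of $n$ closed curves, the waists of the necks, and its complement consists of the $r$ sheets.

The symmetry respects the adjacency of the sheets, so it either preserves each sheet or reverses their order. Reversal is impossible, since $n_1\ne n_N$. Thus the top end is preserved, and so is the upward direction.

The symmetry also fixes the centroid of the waists. It is therefore a rotation about a vertical axis or a reflection in a vertical plane. In the first case, replace it by a power whose angle lies in $[2\pi/3,4\pi/3]$.

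A subsequence of these symmetries now converges to a non-trivial isometry of the horizontal plane that preserves every layer. This is a contradiction. ∎

## VII. Conclusions and Open Questions

Reversing the sign of every second charge turns the equilibrium of a pinned chain into a convex problem, and algebraicity carries the solution back to generic neck sizes. For the types (8) this gives the exact number of balanced configurations and shows that all are non-degenerate. Through Traizet's theorem, every genus $g>(r-1)(r-2)/2$ is realized by an embedded minimal surface with $r$ ends.

Several questions are left open.

The first is the range $r-2\le g\le(r-1)(r-2)/2$ of the Hoffman–Meeks conjecture. By Proposition 1, it cannot be reached by balanced configurations satisfying (4), so a different construction is needed.

The second is to find the polynomial $D$ of Proposition 3 explicitly. Our argument shows that it exists, but does not locate its zeros. A formula would give explicit neck sizes for every $g$ and $r$, as in the example with four ends.

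Finally, our proof needs an inner layer with two necks. It would be interesting to know whether, for an arbitrary type with $N\ge3$, all balanced configurations are non-degenerate at a generic point of the quadric $W=0$.
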